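\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\G{{\cal G}}
\def\B{{\cal B}}
\def\U{{\cal U}}
\def\Y{{\cal Y}}
\def\W{{\cal W}}
\def\M{{\cal M}}
\def\gk{\mathfrak{k}}
\def\gm{\mathfrak{m}}
\def\gn{\mathfrak{n}}
\def\gs{\mathfrak{s}}
\def\gu{\mathfrak{u}}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\vol{\mathop{\rm vol}}
\def\hgt{\mathop{\rm ht}}
\def\ad{\mathop{\rm ad}}

\begin{document}

\begin{center}
{\Large\bf The AGT relation with an arbitrary surface defect\\
from twisted $\W$-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the instanton partition function of pure ${\cal N}=2$ gauge theory, for any simple gauge group and a surface defect of any parahoric type, is the scalar product of two Whittaker vectors of a twisted $\W$-algebra. The $\W$-algebra is associated with the principal nilpotent element of the Levi subalgebra dual to the defect. The proof also gives a finite closed formula for every coefficient of the partition function.
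\end{abstract}

\section{Introduction}

The free field realizations of the affine Lie algebras \cite{Waki,FF} can be twisted by twisting the free fields \cite{Sz}. Feh\'er and Pusztai \cite{FP} made this explicit for every automorphism of finite order. They pointed out that the method carries over to $\W$-algebras, since an automorphism that fixes the $sl_2$ embedding lifts to the $\W$-algebra and commutes with the Miura map. The resulting twisted sectors have since acquired a conjectural role in four-dimensional gauge theory, through the relation of Alday, Gaiotto and Tachikawa (AGT) \cite{AGT}.

For pure ${\cal N}=2$ gauge theory, this relation identifies the instanton partition function of Nekrasov \cite{Nek} with the norm of a Whittaker vector \cite{Ga}. It is expected to hold for every simple gauge group $G$ and in the presence of a surface defect, along which $G$ is reduced to a parabolic subgroup $P$. When $P$ is a Borel subgroup, it was proved for all $G$ by Braverman \cite{Br}, the relevant algebra being the dual affine Lie algebra. When there is no defect, it was proved for $SL_N$ in \cite{SV,MO} and for all simply-laced groups in \cite{BFN}. Keller, Mekareeya, Song and Tachikawa \cite{KMST} predicted that the other groups require twisted sectors, and checked this for one instanton. For a general $P$, the $\W$-algebra of the principal nilpotent element of the dual Levi subalgebra was proposed in \cite{BFFR,Wy,Ta}. For $SL_N$ this proposal was tested at low orders in \cite{Wy,KT} and studied geometrically in \cite{Ne}. We know of no published proof for an intermediate defect outside type $A$.

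The aim of this paper is to prove the relation for all groups and all defects. We allow any parahoric subgroup of the loop group, which is more general than a parabolic subgroup of $G$. The additional defects lead to twists by automorphisms other than those of the Dynkin diagram, and to nilpotent elements that need not be principal in a Levi subalgebra of the underlying simple Lie algebra. The result concerns partition functions. We do not construct an action of the $\W$-algebra on intersection cohomology, as \cite{BFN} does in its setting.

Our method is to express both sides through the Borel case. On the geometric side, a Borel structure is a parahoric structure together with a section of a flag bundle. Localization on the affine Grassmannian of the Levi group then recovers the parahoric partition function from the Borel one. On the algebraic side, the same expression turns out to be a matrix element between two cocycles of a twisted BRST complex.

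Several ingredients have earlier sources. The link between the affine Grassmannian and Whittaker vectors is developed in \cite{BF,GR}. The normalization of Whittaker vectors by Gamma functions comes from \cite{GW}, and we use the reflection argument that underlies the dynamical Weyl group \cite{EV}. Our BRST complex is a twisted form of the `minus' reduction \cite{FKW,Ar,KW2}. A degree count is also used in \cite{BFN} to obtain the Whittaker conditions.

Section 2 fixes the notation and states two lemmas. Section 3 contains the geometric argument and the closed formula, Proposition 3. Section 4 treats the twisted $\W$-algebra and ends with the main result, the Theorem of subsection 4.3. The second lemma is proved in appendix A. Two small examples are worked out in appendix B.

\section{Definitions and conventions}

Let $G$ be a simple, simply connected complex Lie group and $I\ni0$ the set of nodes of its extended Dynkin diagram. We write $\alpha_i$ and $\beta_i$ for the simple roots and simple coroots of the untwisted affine Lie algebra, and $\delta$ for its minimal positive imaginary root. We put $\Lambda=\oplus_i\Z\beta_i$ and $|\sum\theta_i\beta_i|=\sum\theta_i$.

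A defect is specified by a proper subset $J\subset I$. The $\beta_j$ with $j\in J$ span a sublattice $\Lambda_J$, with positive cone $\Lambda_J^+$. A {\em degree} is a coset $n\in\Lambda/\Lambda_J$, written as $n=\sum_{i\notin J}n_i\beta_i$. Let $M$ be the Levi subgroup of type $J$ of the simply connected affine Kac--Moody group. It is a finite dimensional reductive group with simply connected derived group. Its Borel subgroup is denoted by $B_M$ and its set of positive roots by $R_J$.

\subsection{The partition functions}

Let $\G_J$ be Kashiwara's flag scheme of type $J$. Let $\B_J^n$ be the smooth variety of maps $\P^1\to\G_J$ of degree $n$ that send $\infty$ to the base point \cite{BFG}. It classifies $G$-bundles on $\P^1\times\P^1$, with coordinates $(x,y)$, that are trivialized along $x=\infty$ and $y=\infty$ and carry a parahoric structure of type $J$ along $y=0$. If $0\notin J$, this structure is a reduction to a parabolic subgroup of $G$. If $J=I\setminus\{0\}$, then $\G_J$ is the thick affine Grassmannian and $\B_J^n$ is the moduli space ${\rm Bun}_G^d$ of framed bundles of instanton number $d=n_0$.

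The maximal torus of $G$ and the rotations of $x$ and $y$ form a torus $\mathbf T$ acting on these spaces. Its equivariant parameters are the weight $\ve_1$ of the $x$-line and the variables $a_i=\alpha_i(a)$, $i\in I$. Here $a$ lies in the affine Cartan subalgebra and $\delta(a)=\ve_2$ is the weight of the $y$-line. Signs are chosen so that the tangent weights of $\G_\emptyset$ at the base point are the $\alpha(a)$ with $\alpha$ a positive root. Scalars are extended to the field $F$ of rational functions of these parameters.

If a $\mathbf T$-variety $U$ has finitely many fixed points $p$, then $[U]=\sum_pc_p[p]$ in the localized equivariant Chow group \cite{EG}. The equivariant volume is $\vol U=\sum_pc_p$. It is preserved by proper birational equivariant maps.

The Uhlenbeck space $\U_G^d\supset{\rm Bun}_G^d$ of \cite{BFG} is an affine cone with a single fixed point. On a suitable cyclic cover of the $y$-line, parahoric bundles become equivariant $G$-bundles \cite{BS,KT}. This realizes $\G_J$ as a closed subscheme of the thick Grassmannian of the cover, and $\B_J^n$ as a closed subvariety of some ${\rm Bun}_G^d$. We denote the closure of $\B_J^n$ in $\U_G^d$ by $\U_J^n$. The coefficients of the instanton partition function are
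\begin{equation}
Z_J^n=\vol\U_J^n .
\end{equation}
They are homogeneous of degree $-\dim\B_J^n$, so {\em we set $\ve_1=1$ from now on}.

Put ${\cal O}=\C[[s]]$ and ${\cal K}=\C((s))$. Let $A$ be the local ring of $\P^1_{\cal O}$ at the point $x=\infty$, $s=0$.

\medskip\noindent
{\bf Lemma 1.} {\em A ${\cal K}$-point of $\B_J^n$ extends to an ${\cal O}$-point of $\U_J^n$ if and only if}

(a) {\em the map $\P^1_{\cal K}\to\G_J$ extends to ${\rm Spec}\,A$, and}

(b) {\em the bundle is trivial on every line $y=y_0$ for which $y_0\in\overline{\cal K}$ is not integral over ${\cal O}$.}

\noindent
{\em If $0\notin J$, the same criterion holds for the parabolic Uhlenbeck space of \cite{BFG}.}

\medskip\noindent
{\em Proof.} We use the construction of the spaces in \cite[Sections 4 and 9]{BFG}. The space $\U_G^d$ is closed in the product of the scheme of based quasi-maps to the thick Grassmannian and the space of monic polynomials in $y$ of degree $d$. The polynomial of a bundle vanishes exactly on the lines $y=y_0$ where the bundle is non-trivial, so its integrality is condition (b). The parabolic Uhlenbeck space is closed in the product of $\U_G^d$ and the scheme of based quasi-maps to $\G_J$.

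A based quasi-map to $\G_J$ consists of vector valued polynomials $v_i(x)$, $i\notin J$. The extremal component $\pi_i$ of $v_i$ is monic of degree $n_i$, and the other components have lower degree. The ratios $v_i/\pi_i$ generate the coordinate ring of the big cell. Hence (a) says that these ratios lie in $A$, which is the case if the $v_i$ have integral coefficients. Conversely, assume (a). The components of $v_i$ have no common zero over $\overline{\cal K}$, so no zero of $\pi_i$ specializes to $x=\infty$. Thus $\pi_i$ is integral, and then so is $v_i$.

Finally, condition (a) is unaffected by the closed embedding of $\G_J$ in the Grassmannian of the cover. If $0\notin J$, it also implies the corresponding condition for the projection of $\G_J$ to the Grassmannian. {\em Q.E.D.}
\medskip

Suppose that two $\mathbf T$-varieties with finitely many fixed points share an invariant dense open subset, and that the same ${\cal K}$-points of this subset extend in both. Then the closure of the subset in their product is proper over each, so their volumes agree. In particular, $Z_J^n$ is independent of the cover, and for $0\notin J$ it is the partition function defined in \cite{Br}.

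\subsection{The dual Lie algebra}

Let $\gk$ be the affine Lie algebra with simple roots $\beta_i$, simple coroots $\alpha_i$ and Chevalley generators $e_i,f_i$. We fix an invariant form, with $(\beta_i,\beta_i)=2d_i>0$ and $(a,\beta_i)=d_ia_i$. The grading of $\gk$ by $\Lambda/\Lambda_J$ gives
\begin{equation}
\gk=\gn^-\oplus\gm\oplus\gn ,
\end{equation}
where the Levi subalgebra $\gm$ is the part of degree zero.

Let $(e,h,f)$ be a principal $sl_2$-triple of $\gm$ with $h=\sum_{\alpha\in R_J}\alpha$. For $i\notin J$, the part of $\gn$ of degree $\beta_i$ is an irreducible $\gm$-module with lowest vector $e_i$. Its highest vector $x_i$ has $h$-weight $m_i=-\la h,\beta_i\ra\geq0$, and so does $f_i$. With $\Delta_i=1+m_i/2$ one has $\dim\B_J^n=2\sum_in_i\Delta_i$.

Let $V(a)$ be the Verma module of $\gk$ over $F$ with highest weight $-a-\rho$ and highest vector $v$. It is irreducible. Its completion contains a unique vector $w=\sum_\theta w_\theta$, with $w_\theta$ of weight $-a-\rho-\theta$, and it carries a unique functional $w^*$, such that
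\begin{equation}
w_0=v,\qquad e_iw=-w,\qquad w^*(v)=1,\qquad w^*\circ f_i=w^*\qquad(i\in I).
\end{equation}
The Casimir operator gives
\begin{equation}\label{rec}
q(\theta)\,w_\theta=\sum_{i\in I}d_if_iw_{\theta-\beta_i},\qquad
q(\theta)=(a,\theta)+\tfrac12(\theta,\theta).
\end{equation}
The degree zero part $V_J(a)$ of $V(a)$ is a Verma module of $\gm$, with Whittaker vector $w_J(a)=\sum_{\gamma\in\Lambda_J^+}w_\gamma$. We shall need the functions
\begin{equation}
\Gamma_J(a)=\prod_{\alpha\in R_J}\Gamma(1+\alpha(a)),\qquad
g_\mu(a)=\frac{\Gamma_J(a+\mu)}{\Gamma_J(a)}\quad(\mu\in\Lambda).
\end{equation}
The $g_\mu$ are rational.

For an $\gm$-module $X$, square brackets denote classes in $X/\sum_{j\in J}(f_j-1)X$. Fix a representative $\dot w$ of the longest element of the Weyl group of $\gm$. Let $E$ be a finite dimensional irreducible $\gm$-module with weights in $\Lambda$ and highest vector $u$. Since $a$ is generic, $E\otimes V_J(a)$ is a direct sum of Verma modules. Hence there are unique homomorphisms $\varphi_\mu:V_J(a+\mu)\to E\otimes V_J(a)$, indexed by the weights $-\mu$ of $E$, such that
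\begin{equation}\label{branch}
u\otimes w_J(a)=\sum_\mu\varphi_\mu\bigl(w_J(a+\mu)\bigr).
\end{equation}

\medskip\noindent
{\bf Lemma 2.} {\em There is a non-zero complex number $\kappa_E$, multiplicative in the highest weight of $E$, for which}
\begin{equation}\label{key}
\sum_\mu g_\mu(a)\,[\varphi_\mu(v)]=\kappa_E\,[\dot wu\otimes v].
\end{equation}

The proof is given in appendix A.

\section{From the Borel defect to an arbitrary defect}

\subsection{Recall of the Borel case}

We abbreviate $Z^\theta=Z^\theta_\emptyset$, and put $Z^\theta=0$ if some $\theta_i<0$. In our conventions the main theorem of \cite{Br} has the following consequence.

\medskip\noindent
{\bf Proposition 1 \cite{Br}.} {\em For every $G$ one has $Z^\theta(a)=w^*(w_\theta)$. Equivalently,}
\begin{equation}\label{toda}
Z^0=1,\qquad q(\theta)Z^\theta=\sum_{i\in I}d_iZ^{\theta-\beta_i}.
\end{equation}

\subsection{Localization on the affine Grassmannian of $M$}

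Fix a degree $n$ with all $n_i\geq0$. We call $\theta\in n$ {\em deep} if $\alpha_j(\theta)$ is sufficiently large for all $j\in J$, the bound depending on $n$.

\medskip\noindent
{\bf Proposition 2.} {\em There are elements $\ell_\mu\in F$, indexed by $\mu\in n$ and almost all zero, such that}
\begin{equation}\label{geom}
Z_J^n=\sum_\mu\ell_\mu,\qquad
Z^\theta(a)=\sum_\mu\frac{\ell_\mu}{g_\mu(a)}\,Z^{\theta-\mu}(a+\mu)\quad\hbox{\em for all deep }\theta\in n.
\end{equation}

\medskip\noindent
{\em Proof. Step 1: the coefficients.} The projection $\G_\emptyset\to\G_J$ is the flag bundle of an $M$-torsor that is trivialized over the big cell. A point of $\B_J^n$ therefore gives an $M$-bundle on $\P^1$, trivialized away from the zeros of $\prod_i\pi_i$. This is a point of the Beilinson--Drinfeld Grassmannian ${\rm Gr}_M$, which is ind-projective over the space of monic polynomials.

Let $X$ be the closure of $\B_J^n$ in $\U_J^n\times{\rm Gr}_M$. The $\pi_i$ are integral on any ${\cal K}$-point that extends to $\U_J^n$, so $X\to\U_J^n$ is proper and birational. At a fixed point of $X$ the $M$-bundle is induced from the maximal torus. The fixed point is determined by the degree $\mu\in n$ of the resulting $B_M$-reduction, and we call it $p_\mu$. Define $\ell_\mu$ by
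\begin{equation}\label{loc}
[X]=\sum_\mu\ell_\mu[p_\mu].
\end{equation}
This gives the first formula in (\ref{geom}).

{\em Step 2: a dimension estimate.} The $M$-bundles over $X$ are trivialized near $x=\infty$. Keeping the trivialization to a high finite order gives an equivariant map $X\to S$. Here $S$ is a smooth algebraic space of finite type that parametrizes $M$-bundles ${\cal E}$ with level structure. On $S$ there is a bound $h^1(\ad{\cal E}(-\infty))\leq c$.

Let $\Y\to S$ be the space of Drinfeld's generalized $B_M$-reductions \cite{BG} of degree $\theta$ that are non-degenerate and standard at $\infty$. Let $\Y^\circ$ be the open part of genuine reductions, and put $D=\la h,\theta\ra$. A fibre of $\Y\to S$ is stratified by the defect $\gamma\in\Lambda_J^+$. A stratum is the product of a space of divisors of dimension $|\gamma|$ and the space of based sections of the flag bundle of degree $\theta-\gamma$.

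Along such a section, the vertical tangent bundle $T$ is filtered by line bundles of degrees $\alpha(\theta-\gamma)$, $\alpha\in R_J$. By Riemann--Roch, the stratum has dimension at most $D-|\gamma|+h^1(T(-\infty))$. Since $T$ is a quotient of $\ad{\cal E}$, the last term is at most $c$. For deep $\theta$ it vanishes whenever $|\gamma|\leq c$. Thus $\Y^\circ\to S$ is smooth of relative dimension $D$, and the fibres of $\Y\setminus\Y^\circ$ have dimension less than $D$.

{\em Step 3: pulling back.} For an invariant closed subvariety $X'\subset X$, let $Y(X')$ be the closure of $X'\times_S\Y^\circ$ in $X\times_S\Y$. By Step 2, $[Y(X')]$ is the refined intersection product, over the smooth space $S$, of $[X']$ with the closure of $\Y^\circ$. This product is a linear operation on equivariant Chow groups. Each fibre of $\Y$ over a point $p_\mu$ has only one fixed point, so (\ref{loc}) yields
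\begin{equation}\label{pull}
\vol Y(X)=\sum_\mu\ell_\mu\vol Y(p_\mu).
\end{equation}

{\em Step 4: the left hand side.} The variety $\B_\emptyset^\theta=\B_J^n\times_S\Y^\circ$ is open and dense in $Y(X)$. Take one of its ${\cal K}$-points. Over the big cell of $\G_J$, its $B_M$-reduction is a rational map $\phi$ to $M/B_M$. By Lemma 1, the point extends to $\U_\emptyset^\theta$ exactly when its image in $\B_J^n$ extends to $\U_J^n$ and $\phi$ extends to ${\rm Spec}\,A$.

The first condition says that the image extends to $X$. In that case the reduction extends uniquely to a generalized reduction over ${\cal O}$. Its Pl\"ucker line subsheaves are saturated in codimension one, so it is non-degenerate at $x=\infty$, $s=0$ exactly when $\phi$ is regular there. Hence the same ${\cal K}$-points extend to $\U^\theta_\emptyset$ and to $Y(X)$. We conclude that $\vol Y(X)=Z^\theta(a)$.

{\em Step 5: the right hand side.} Fix $\mu$ and put $\gamma=\theta-\mu$. For $\nu\in\Lambda$, let $N_\nu$ be the group of $\C((x^{-1}))$-points of the big cell of $M/B_M$ whose $\alpha$-coordinate has degree less than $\alpha(\nu)$ in $x$, for all $\alpha\in R_J$. Consider the quasi-maps from the affine line to $M/B_M$ whose extremal components are monic of degrees $\gamma_j$ and whose expansion at infinity lies in $N_\nu$. Let ${\cal Z}_\nu$ be the closure of the genuine maps among them. We let $\mathbf T$ act so that the coefficient of $x^{-l}$ in the $\alpha$-coordinate has weight $\alpha(a+\mu)+l$.

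Trivializing the bundle of $p_\mu$ over the affine line identifies $Y(p_\mu)$ with ${\cal Z}_\mu$. Step 4, applied to $n=0$, gives $\vol{\cal Z}_0=Z^\gamma(a+\mu)$.

Choose $\nu$ with $\alpha(\nu)\geq\max(0,\alpha(\mu))$ for all $\alpha\in R_J$. Consider the maps from ${\cal Z}_\nu$ to the smooth spaces $N_\nu/N_\mu$ and $N_\nu/N_0$. Along their fibres over the base points, these maps are submersive at genuine sections, because $H^1(T(-\infty))=0$. By Step 2 the remaining parts of these fibres have smaller dimension. So the base points pull back to $[{\cal Z}_\mu]$ and $[{\cal Z}_0]$. The two volumes are therefore $\vol{\cal Z}_\nu$ times the products of the respective tangent weights, and
\begin{equation}
\frac{\vol{\cal Z}_\mu}{\vol{\cal Z}_0}
=\prod_{\alpha\in R_J}\frac{\prod_{l=1-\alpha(\nu)}^{-\alpha(\mu)}(\alpha(a+\mu)+l)}{\prod_{l=1-\alpha(\nu)}^{0}(\alpha(a+\mu)+l)}
=\frac1{g_\mu(a)} .
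\end{equation}
Substitution in (\ref{pull}) gives the second formula in (\ref{geom}). {\em Q.E.D.}

\subsection{A closed formula}

Let $V(a)_n$ be the part of $V(a)$ of degree $-n$. The action of $U(\gn)_n$ defines an $\gm$-module map
\begin{equation}\label{coind}
V(a)_n\to U(\gn)_n^*\otimes V_J(a).
\end{equation}
It is injective because $V(a)$ is irreducible, and thus bijective by comparison of characters. A character $\eta$ of $\gn$ restricts to an element $\eta^n\in U(\gn)_n^*$. The vector with components $\eta^n\otimes v$ is then the unique eigenvector of $\gn$ with eigenvalue $\eta$ and top component $v$.

Let $\eta_0$ be the character by which $\gn$ acts on $w$. Then $\eta_0^n$ is a highest vector of weight $-\sum_{i\notin J} n_i\beta_i$, and it generates an irreducible $\gm$-module $E_n$. By Lemma 2, $\kappa_{E_n}=\prod_i\kappa_i^{n_i}$ for certain $\kappa_i\in\C^*$. Let $\eta^+$ be the character obtained from $\dot w\eta_0$ by multiplying its component of degree $\beta_i$ by $\kappa_i$. It vanishes on all root spaces except those of the $x_i$. {\em We normalize $x_i$ by $\eta^+(x_i)=1$}, a choice independent of $a$. Let $w'=\sum_nw'_n$ be the eigenvector of $\gn$ with eigenvalue $\eta^+$ and top component $v$.

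\medskip\noindent
{\bf Proposition 3.} {\em For every $G$, $J$ and $n$ one has $Z_J^n=w^*(w'_n)$. Explicitly,
\begin{equation}\label{closed}
Z_J^n(a)=\sum_\mu g_\mu(a)\sum_{\gamma\in\Lambda_J^+}Z^{\mu-\gamma}(a)\,Z^\gamma(-a-\mu),
\end{equation}
where $-\mu$ runs over the distinct weights of $E_n$, both sums are finite, and the $Z^\theta$ are given by (\ref{toda}).}

\medskip\noindent
{\em Proof.} Under (\ref{coind}), the part of $w$ of degree $-n$ is $\eta_0^n\otimes w_J(a)$. Apply $w^*$ to the weight components of (\ref{branch}) with $u=\eta_0^n$. By Proposition 1,
\begin{equation}\label{alg}
Z^\theta(a)=\sum_\mu b_\mu F_\mu(\theta)\quad(\theta\in n),\qquad
b_\mu=w^*(\varphi_\mu(v)),\quad F_\mu(\theta)=Z^{\theta-\mu}(a+\mu).
\end{equation}
By (\ref{toda}), $F_\mu$ is an eigenfunction, with eigenvalue $q(\mu)$, of the operator
\begin{equation}
({\cal T}f)(\theta)=q(\theta)f(\theta)-\sum_{j\in J}d_jf(\theta-\beta_j)
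\end{equation}
on functions on the coset $n$. These eigenvalues are distinct. Moreover $F_\mu(\theta)\neq0$ for $\theta-\mu\in\Lambda_J^+$, since (\ref{toda}) makes it a sum of positive terms when all $a_j$ are large and positive. Thus any finite set of the $F_\mu$ is linearly independent on deep $\theta$.

Comparison of (\ref{geom}) and (\ref{alg}) now gives $\ell_\mu=g_\mu b_\mu$. Since $w^*$ vanishes on the images of the $f_j-1$, Lemma 2 yields
\begin{equation}
Z_J^n=\sum_\mu g_\mu b_\mu=\kappa_{E_n}\,w^*(\dot w\eta_0^n\otimes v)=w^*(w'_n).
\end{equation}

Finally, $\theta\mapsto Z^{\mu-\theta}(-a-\mu)$ is an eigenfunction of the transpose of ${\cal T}$ with eigenvalue $q(\mu)$. Its pairing with $F_{\mu'}$ is a finite sum, which vanishes for $\mu'\neq\mu$ and equals $1$ for $\mu'=\mu$. Pairing it with (\ref{alg}) shows that $b_\mu$ is the inner sum in (\ref{closed}). {\em Q.E.D.}

\section{Whittaker vectors of twisted $\W$-algebras}

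\subsection{The $\W$-algebra and its twisted BRST complex}

Choose a node $i_0\notin J$. By \cite[Chapter 8]{Kac}, $[\gk,\gk]$ is the centrally extended loop algebra of a simply-laced simple Lie algebra $\gs$, twisted by an automorphism $\sigma$ of finite order, in such a way that $e_i,f_i\in\gs^\sigma$ for $i\neq i_0$. It is spanned by the centre and the elements $xt^p$ with $\sigma x=\exp(2\pi{\rm i}p)x$. The level of $V(a)$ is
\begin{equation}\label{level}
k=-h^\vee_\gs-\ve_2 .
\end{equation}
If $0\notin J$, we take $i_0=0$, and $\sigma$ is a diagram automorphism. It is trivial, with $\gs={\rm Lie}\,G$, if $G$ is simply-laced. For $G=B_r,C_r,F_4,G_2$ it has order $2,2,2,3$, and $\gs=A_{2r-1},D_{r+1},E_6,D_4$.

The triple $(e,h,f)$ lies in $\gs^\sigma$. Let $\gs=\oplus_j\gs_j$ be the grading by $\ad h$, and normalize $e$ by $(e,f_j)=1$ for $j\in J$. The algebra $\W=\W^k(\gs,e)$ is the BRST cohomology of the currents of $\gs$ at level $k$, ghosts $\psi_x,\psi_x^*$ for $\gs_{<0}$, and neutral bosons $\Phi_x$ for $\gs_{-1}$ \cite{KRW}. We use the following facts from \cite[Theorem 4.1]{KW} and \cite{DSK}.

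\medskip
(W1) For $x\in\gs_{\geq0}$, adding a ghost bilinear to the current $x$ gives a current $\hat x$. These generate an affine vertex algebra of $\gs_{\geq0}$, whose central term is supported on $\gs_0$ and differs from $k(\,,)$ by a form independent of $k$. The algebra $\W$ is freely generated by BRST closed fields $W^x$ of conformal weight $1+j/2$, where $x$ runs over a homogeneous basis of the centralizer $\gs^e$ and $x\in\gs_j$. The difference $W^x-\hat x$ is a differential polynomial in the $\Phi$ and in the $\hat y$ with $y\in\gs_{j'}$, $0\leq j'<j$.

(W2) Give $\hat y$, $y\in\gs_j$, filtration degree $1+j/2$, give $\Phi$ filtration degree $1/2$, and let derivatives count zero. The part of $W^x$ of filtration degree equal to its conformal weight is a polynomial $P_x$ on $e+\gs_{\leq1}$. This space is the product of the group $\exp\gs_{<0}$ and the Slodowy slice, and the $P_x$ freely generate the ring of invariant polynomials.
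\medskip

By averaging, we take $x\mapsto W^x$ to be equivariant for $\sigma$ and for the centre of $\gm\cap\gs^\sigma$. The Miura map is obtained by setting $\hat y=0$ for $y\in\gs_{>0}$.

The automorphism $\tau=\sigma\circ\exp(\pi{\rm i}\ad h)$ fixes the triple, so it acts on the BRST algebra and on $\W$. We give $x\in\gs_j$ conformal weight $1+j/2$. In a $\tau$-twisted module we expand a field of weight $\Delta$ as $\sum_pA[p]z^{-p-\Delta}$. The operators $x[p]+\frac k2(h,x)\delta_{p,0}$ then satisfy the relations of the $xt^p$. Hence $V(a)$ is a $\tau$-twisted module of the affine vertex algebra. All modes are labelled by elements $u=xt^p$ of $\gk$, and we write them as $\hat u$, $\psi_u$, $\Phi_u$ and $W[u]$. They have the same degree in $\Lambda/\Lambda_J$ as $u$. The ghost mode dual to $\psi_u$ is $\psi_u^*$.

Let $\gu$ be the span of the $xt^p$ with $x\in\gs_{<0}$. Write $\gu=\gu_+\oplus\gu_-$ according to the positive and negative roots of $\gk$, so that $\gu_+\subset\gn$ and $f_j\in\gu_-$ for $j\in J$. The Fock space of the twisted ghosts and neutral bosons is generated by a vector $|0\ra$. This vector is annihilated by the $\psi_u$ and $\Phi_u$ with $u\in\gu_+$, and by the $\psi_u^*$ with $u\in\gu_-$. Let ${\cal C}$ be the tensor product of $V(a)$ with this Fock space. The BRST charge acts on ${\cal C}$ as
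\begin{equation}\label{Q}
Q=Q_0+\sum_u\bigl(\Phi_u-\chi(u)\bigr)\psi_u^*,\qquad\chi(xt^p)=\delta_{p,0}(e,x).
\end{equation}
Here $Q_0$ is the semi-infinite differential of $\gu$, the sum runs over a basis of $\gu$, and $\Phi_u=0$ unless $u$ has $h$-weight $-1$. The cohomology
\begin{equation}
\M(a)=H({\cal C},Q)
\end{equation}
is a $\tau$-twisted $\W$-module graded by $\Lambda/\Lambda_J$. We denote the class of $v\otimes|0\ra$ by $|a\ra$.

\subsection{The twisted Verma module}

\noindent
{\bf Proposition 4.} {\em The degree zero part of $\M(a)$ is the line spanned by $|a\ra$; let $\la a|$ be the dual covector. The ordered monomials in the $W[u]$, with $u$ in a homogeneous basis of $(\gn^-)^e$, give a basis of $\M(a)$ when applied to $|a\ra$. Those with $u\in\gn^e$ give a basis of the graded dual when applied to $\la a|$. Thus $\M(a)$ is an irreducible Verma module of $\W$.}

\medskip\noindent
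{\em Proof.} We first identify $\M(a)$ with a twisted Miura module. Grade ${\cal C}$ by $h$-weight, counting $v\otimes|0\ra$ and the $\Phi_u$ as having weight zero. Then $Q_0$ preserves the weight and the other terms of (\ref{Q}) raise it. The modes of $\W$ do not lower it, and their weight preserving part is their Miura image.

The module $V(a)$ is free over $\gu_-$. Being irreducible, it is also cofree over $\gu_+$. Its semi-infinite cohomology is therefore concentrated in ghost number zero \cite[Theorem 2.1]{Vo}, and its character is the Euler characteristic. In the latter, the ghosts of $\gu_-$ cancel the negative roots of negative $h$-weight, and the ghosts of $\gu_+$ cancel the negative roots of positive $h$-weight. What remains is the character of a Verma module of the twisted affine algebra of $\gs_0$, and it lies in $h$-weight zero. In each degree the $h$-weights of ${\cal C}$ are bounded above. Hence $\M(a)\simeq H({\cal C},Q_0)$, with $\W$ acting through the Miura map.

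The currents $\hat x$, $x\in\gs_0$, act on $H({\cal C},Q_0)$. Their zero modes act on $|a\ra$ by an element $\xi$ of the Cartan subalgebra of $\gs^\sigma$. The coordinates of $\xi$ and the level $k$ are algebraically independent, so the corresponding Verma module is irreducible. By comparison of characters, $\M(a)$ is the tensor product of this Verma module and the Fock space of the $\Phi$.

Now regard this tensor product as a module over $\C(k)[\xi]$, filtered as in (W2), with $\xi$ of filtration degree one. The associated graded space is the polynomial ring in $\xi$ and the creation modes. Collect the creation modes in a series $X(z)$ with values in $\gs_0\oplus\gs_1$. For $u=xt^p\in(\gn^-)^e$, the operator $W[u]$ acts on this ring as multiplication by the appropriate coefficient of $P_x(e+\xi+X(z))$. That coefficient is $dP_x(e+\xi)$ applied to the modes of the same degree as $u$, plus a polynomial in modes of degree closer to zero.

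Since $\xi$ is regular in $\gs$, $\ad\xi$ is invertible on $\gs_{<0}$, while $\ad e$ raises the $h$-weight. Therefore
\begin{equation}
\gs_{\leq1}=[\gs_{<0},e+\xi]\oplus\gs_0\oplus\gs_1 .
\end{equation}
By (W2), the $dP_x(e+\xi)$ form a basis of $(\gs_0\oplus\gs_1)^*$. By equivariance, the linear parts above form a basis of the creation modes in each degree. So the coefficients are algebraically independent over $\C(k,\xi)$. The ordered monomials are then linearly independent, and a dimension count shows that they form a basis.

The graded dual of $\M(a)$ is the tensor product of a right Verma module and a right Fock space. The same argument applies to it with the positive modes. {\em Q.E.D.}

\subsection{The AGT relation}

Let $\eta^-$ be the character of $\gn^-$ that equals $1$ on the $f_i$, $i\notin J$, and vanishes on the other root spaces. Note that $x_i\in\gn^e$ and $f_i\in(\gn^-)^e$, and that $W[x_i]$ and $W[f_i]$ are modes of generators of conformal weight $\Delta_i$.

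\medskip\noindent
{\bf Theorem.} {\em Let $G$ be any simple, simply connected group and $J$ any proper subset of $I$. The $\tau$-twisted Verma module $\M(a)$ of $\W^k(\gs,e)$ at the level (\ref{level}) has a unique Whittaker vector $|\Psi\ra=\sum_n|\Psi_n\ra$ and a unique Whittaker covector $\la\Psi|=\sum_n\la\Psi_n|$, defined by $|\Psi_0\ra=|a\ra$, $\la\Psi_0|=\la a|$ and
\begin{equation}\label{whit}
W[u]\,|\Psi\ra=\eta^+(u)|\Psi\ra\quad(u\in\gn^e),\qquad
\la\Psi|\,W[u]=\eta^-(u)\la\Psi|\quad(u\in(\gn^-)^e).
\end{equation}
For every degree $n$,}
\begin{equation}\label{main}
Z_J^n=\la\Psi_n|\Psi_n\ra .
\end{equation}

\medskip\noindent
{\em Proof.} Uniqueness follows from the two bases of Proposition 4. For existence we use the vector $w'\otimes|0\ra$ and the functional $w^*\otimes\la0|$.

The only terms of $Q$ that can act non-trivially on $|0\ra$ are those in which every $\psi_u^*$ has $u\in\gu_+$. Such a $u$ annihilates $w'$, because it has negative $h$-weight while $\eta^+$ is supported in the weights $m_i\geq0$. Also $\Phi_u|0\ra=0$ and $\chi(u)=0$, and the cubic ghost term annihilates $|0\ra$ since $\gu_+$ is a subalgebra. So $w'\otimes|0\ra$ is a cocycle. Similarly, $w^*\circ u=\chi(u)w^*$ for $u\in\gu_-$, which shows that $w^*\otimes\la0|$ vanishes on coboundaries.

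Let $|\Psi\ra$ and $\la\Psi|$ be the induced vector and covector. By Proposition 3,
\begin{equation}
\la\Psi_n|\Psi_n\ra=w^*(w'_n)=Z_J^n .
\end{equation}
It remains to verify (\ref{whit}).

Let $u\in\gn^e$ have degree $n\neq0$ and $h$-weight $j$, and put $\Delta=1+j/2$. The algebra $\gn$ is generated by its components of degree $\beta_i$, so $j\leq\sum_in_im_i$. That is,
\begin{equation}\label{bound}
\Delta\leq\sum_in_i\Delta_i-\Bigl(\sum_in_i-1\Bigr).
\end{equation}
Expand $W[u]$ in products of the modes $\hat y$ and $\Phi_y$, with the factors of positive degree on the right. Commutators lower the filtration degree, and so do the corrections in the twisted normal ordering formula \cite[eq.~(4.9)]{FP}. Thus each product has filtration degree at most $\Delta$. By (W1), the only term of filtration degree $\Delta$ that consists of a single factor is $\hat u$.

On $w'\otimes|0\ra$, a factor $\Phi_y$ of positive degree acts by zero, and a factor $\hat y$ of positive degree acts by $\eta^+(y)$. A product therefore contributes only if all its positive factors are among the $\hat x_i$. Since its total degree is $n$, it must then contain each $\hat x_i$ at least $n_i$ times. Its filtration degree is consequently at least $\sum_in_i\Delta_i$.

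By (\ref{bound}), this forces $n=\beta_i$ and $\Delta=\Delta_i$ for some $i$. In that case $u$ is a multiple of $x_i$, and the only contribution is that of $\hat u$, namely $\eta^+(u)$. In all other cases both $W[u]|\Psi\ra$ and $\eta^+(u)$ vanish. This proves the first relation in (\ref{whit}). The second follows in the same way, with the factors of negative degree on the left and $f_i$ in place of $x_i$. {\em Q.E.D.}
\medskip

When $\ve_1$ is restored, (\ref{main}) reads
\begin{equation}
Z_J^n=\ve_1^{-2\sum_in_i\Delta_i}\la\Psi_n|\Psi_n\ra
\quad\hbox{in}\quad\M(a/\ve_1),\qquad k+h^\vee_\gs=-\frac{\ve_2}{\ve_1}.
\end{equation}
The scalar product is an entry of the inverse Gram matrix of the two bases of Proposition 4, namely the one indexed by $\prod_iW[f_i]^{n_i}$ and $\prod_iW[x_i]^{n_i}$. Another normalization of the $x_i$ would only rescale the instanton counting parameters by constants.

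\section{Concluding remarks}

For $0\notin J$, the element $e$ is principal in a $\sigma$-stable Levi subalgebra of $\gs$, and the Theorem is the equality of partition functions proposed in \cite{BFFR,Wy,Ta}, now for every gauge group. At one end, $J=\emptyset$ is the theorem of \cite{Br}, which we used as input. At the other end, $J=I\setminus\{0\}$ is the relation formulated in \cite{KMST}, whose simply-laced case follows from \cite{BFN}.

For $0\in J$ one also meets automorphisms of higher order and distinguished nilpotent elements. For example, $G=E_8$ with $J$ of type $A_4\times A_4$ gives the $\W$-algebra of the orbit $E_8(a_7)$, twisted by an automorphism of order five.

Two problems remain open here. The first is to lift (\ref{main}) to an isomorphism between $\M(a)$ and the equivariant intersection cohomology of the spaces $\U_J^n$, compatible with integral forms. The second is to include matter fields. This should require the twisted chiral primary fields whose free field construction was raised as a problem in \cite{FP}.

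\appendix

\section{Proof of Lemma 2}

Only $[\gm,\gm]$ matters, and we regard the $a_j$, $j\in J$, as complex variables. The module $E\otimes V_J(a)$ is freely generated by $E\otimes v$ over the negative nilpotent subalgebra of $\gm$. So the left hand side of (\ref{key}) equals $[X(a)\otimes v]$ for a unique $X(a)\in E$. We show that $X$ is a polynomial and then bound its growth.

Let $A_\mu\in E$ be the coefficient of $v$ in $\varphi_\mu(v)$. The singular vector $\varphi_\mu(v)$ is recovered from $A_\mu$ by the inverse Shapovalov form of $V_J(a)$. Write $w_\gamma={\sf w}_\gamma(a)v$, with ${\sf w}_\gamma(a)$ a polynomial in the $f_j$. The coefficient of $v$ in (\ref{branch}) gives the unitriangular system
\begin{equation}\label{tri}
u=\sum_{\mu,\gamma}{\sf w}_\gamma(a+\mu)A_\mu .
\end{equation}
Hence $X$ is rational, with poles only on hyperplanes $\alpha(a)\in\Z$, $\alpha\in R_J$. Put $\tilde w(a)=w_J(a)/\Gamma_J(a)$ and $\tilde\varphi_\mu=g_\mu\varphi_\mu$. Then
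\begin{equation}\label{tilde}
u\otimes\tilde w(a)=\sum_\mu\tilde\varphi_\mu(\tilde w(a+\mu)),\qquad
[X(a)\otimes v]=\sum_\mu[\tilde\varphi_\mu(v)].
\end{equation}
In Steps 1--3, $a$ is a very general point of a hyperplane $a_j=-m$, with $j\in J$ and $m\in\Z$.

{\em Step 1: the vector $\tilde w$ on the hyperplane.} We claim that $\tilde w$ is holomorphic and non-zero at $a$. For $m\leq0$ this is clear, and even its top component is non-zero. For $m>0$ we claim more precisely that
\begin{equation}\label{emb}
\tilde w(a)=\iota\,\tilde w(s_ja),\qquad\iota:V_J(s_ja)\to V_J(a),\quad v\mapsto f_j^mv .
\end{equation}
The only non-zero $\gamma\in\Lambda_J^+$ for which $q(\gamma)$ vanishes at $a$ is $m\beta_j$. By (\ref{rec}), $w_J$ has at most a simple pole, which is cancelled by $1/\Gamma(1+a_j)$. Both sides of (\ref{emb}) satisfy (\ref{rec}), so it suffices to compare their components for $\gamma=0$ and $\gamma=m\beta_j$. The former vanish. The latter both equal $f_j^mv/m!$ divided by the $s_j$-invariant product $\prod_{\alpha\neq\alpha_j}\Gamma(1+\alpha(a))$. This proves the claim.

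It follows that, for any finite family of homomorphisms $\phi_l:V_J(a+\mu_l)\to E\otimes V_J(a)$,
\begin{equation}\label{star}
\sum_l\phi_l(\tilde w(a+\mu_l))=0\quad\Longrightarrow\quad\sum_l[\phi_l(v)]=0 .
\end{equation}
Indeed, whenever $\alpha_j(a+\mu_l)<0$ we may replace $\phi_l$ by $\phi_l\circ\iota$, which changes neither sum. After this every $\tilde w$ has a non-zero top component. Collect the terms with equal $\mu_l$. Inspecting highest weights one after another shows that each collected homomorphism is zero.

{\em Step 2: Weyl symmetry.} For large $m$, the $\tilde\varphi_\mu$ are regular at $a$ and at $s_ja$. Apply (\ref{star}) to the identity $u\otimes\tilde w(a)=u\otimes\iota\,\tilde w(s_ja)$, expanded by (\ref{tilde}). This gives $[X(a)\otimes v]=[X(s_ja)\otimes f_j^mv]$, that is,
\begin{equation}
X(a)=(1-f_j)^{-a_j}X(s_ja).
\end{equation}
Since $f_j$ is nilpotent on $E$, the prefactor and its inverse are polynomial in $a_j$. By Zariski density the relation holds identically. So the set of polar hyperplanes of $X$ is invariant under the Weyl group of $\gm$.

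{\em Step 3: absence of poles.} Let $m$ be arbitrary. Up to a constant, the Casimir operator of $\gm$ acts on the image of $\tilde\varphi_\mu$ by $(a+\mu,a+\mu)$. For a given $\mu$, at most one other eigenvalue coincides with this one on the hyperplane, and the difference then vanishes to first order. Applying the spectral projector to the regular vector $u\otimes\tilde w(a)$, we see that $\tilde\varphi_\mu(\tilde w(a+\mu))$ has at most a simple pole.

A non-zero homomorphism from a Verma module to $E\otimes V_J(a)$ is injective, and $\tilde w\neq0$. Hence $\tilde\varphi_\mu$ itself has at most a simple pole. Taking residues in (\ref{tilde}) and using (\ref{star}) shows that $X$ is regular along the hyperplane. Every root is conjugate to a simple root, so by Step 2 $X$ is a polynomial.

{\em Step 4: growth.} Let $a$ tend to infinity along a generic ray with parameter $t$, and put $\hgt\mu=\la h,\mu\ra/2$. As $-\mu$ runs over the weights of $E$, $\hgt\mu$ runs from some $-L$ to $L$. The value $L$ is attained only at the lowest weight.

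By (\ref{rec}), ${\sf w}_\gamma=O(t^{-|\gamma|})$. Then (\ref{tri}) gives $A_\mu=O(t^{-L-\hgt\mu})$. The inverse Shapovalov form stays bounded in this limit. So $[\varphi_\mu(v)]=[X_\mu\otimes v]$ with $X_\mu=O(t^{-L-\hgt\mu})$.

For $x\in E$ of weight $-\mu'$, the Casimir operator acts on $[x\otimes v]$, up to the same constant as before, by
\begin{equation}
x\mapsto(a+\mu',a+\mu')\,x+2\sum_{j\in J}d_je_jx .
\end{equation}
The vector $X_\mu$ is an eigenvector of this triangular operator with eigenvalue $(a+\mu,a+\mu)$. Its component of weight $-\mu'$ therefore vanishes unless $\mu-\mu'\in\Lambda_J^+$, and in that case it gains a further factor $O(t^{\hgt\mu'-\hgt\mu})$. Finally $g_\mu=O(t^{2\hgt\mu})$.

Altogether, the component of $X=\sum_\mu g_\mu X_\mu$ of weight $-\mu'$ is $O(t^{\hgt\mu'-L})$. Being a polynomial, $X$ is a constant multiple $\kappa_E\,\dot wu$ of the lowest vector. The $X_\mu$ belong to distinct eigenvalues, and the one of highest weight is $u$. Hence $\kappa_E\neq0$.

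{\em Step 5: multiplicativity.} The left hand side of (\ref{key}) makes sense for reducible $E$ and is compatible with inclusions of modules. Let $u'$ be the highest vector of another irreducible module $E'$. Expand $u'\otimes u\otimes\tilde w(a)$ by (\ref{tilde}), first for $E$ and then for $E'$. The left hand side of (\ref{key}) for the highest vector $u'\otimes u$ becomes
\begin{equation}
\kappa_{E'}\sum_\mu[\dot wu'\otimes\tilde\varphi_\mu(v)]=\kappa_{E'}\kappa_E\,[\dot wu'\otimes\dot wu\otimes v].
\end{equation}
The equality holds because the $f_j$ annihilate $\dot wu'$, so that tensoring with this vector is well defined on classes. {\em Q.E.D.}

\section{The simplest examples}

Take $G=SL_2$, $J=\{1\}$ and $n=\beta_0$. Write $a_1=a$, $a_0=\ve_2-a$ and $\ve=1+\ve_2$. The module $E_n$ is three dimensional, and the terms of (\ref{closed}) with $\mu=\beta_0$, $\beta_0+\beta_1$, $\beta_0+2\beta_1$ give
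\begin{equation}
\frac1{a(a-1)(\ve-a)}+\frac2{\ve_2(1-a^2)}+\frac1{a(a+1)(\ve+a)}=\frac2{\ve_2(\ve^2-a^2)} .
\end{equation}
This is the volume of $\U^1_{SL_2}=\C^2\times(\C^2/\pm1)$. Here $\W$ is the Virasoro algebra, and $|a\ra$ has conformal weight $\Delta=(\ve^2-a^2)/4\ve_2$. The volume equals $\ve_2^{-2}/2\Delta$, the inverse Gram matrix at level one for the generator $\ve_2L(z)$.

For an intermediate defect, take $G=Sp_4$ with $\alpha_1$ long and $\alpha_2$ short, $J=\{1\}$ and $n=\beta_2$. Now (\ref{closed}) gives
\begin{multline}
\frac1{a_1(a_1-1)(a_2+1)}+\frac4{(1-a_1^2)(a_1+2a_2+1)}+\frac1{a_1(a_1+1)(a_1+a_2+1)}\\
=\frac1{(a_2+1)(a_1+a_2+1)(a_1+2a_2+1)} .
\end{multline}
This is the volume of the space $\C^4$ of based quasi-maps of degree one to $G/P=\P^3$.

\end{document}
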